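\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\pl}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dl}{\delta}
\newcommand{\lm}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\z}{\zeta}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\loc}{\operatorname{loc}}
\renewcommand{\d}{\mathrm{d}}

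\begin{document}
\title{Uniqueness and non-uniqueness of the temperature\\ in phase transition problems with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether a bounded weak solution to $\pl_t\be(u)-\dvg\bA(x,t,u,Du)\ni0$ is determined by its data when the coefficients are only measurable in space and time. For the multi-phase Stefan problem with monotone diffusion of $p$-Laplacian type we prove that it is. Uniqueness can fail as soon as the transition temperatures accumulate, and it can fail for a bi-Lipschitz $\be$ arbitrarily close to the identity. For the porous medium equation with a symmetric, uniformly elliptic matrix in dimension $N\ge2$, uniqueness holds for $0<m<2$ and can fail for every $m>2$.
\end{abstract}

\section{Introduction}
When a material changes phase and its conductivity varies irregularly in space and time, its temperature $u$ obeys the parabolic equation
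\begin{equation}\label{Eq:main}
\pl_t\be(u)-\dvg\bA(x,t,u,Du)\ni0\quad\text{ weakly in }E_T.
\end{equation}
Here $E\subset\rr^N$ is bounded and open, $E_T=E\times(0,T)$, and the enthalpy $\be$ is a maximal monotone graph. In the multi-phase Stefan problem it has the form
\begin{equation}\label{Eq:beta}
\be(u)=\be_c(u)+\sum_{j=1}^{\ell}\nu_j\mathcal H_{e_j}(u),\qquad e_1<\dots<e_\ell,\quad \nu_j\ge0,
\end{equation}
where $\mathcal H_e$ is the Heaviside graph with its jump at $e$. The function $\be_c$ is continuous with $\be_c(0)=0$. On each of the $\ell+1$ intervals cut out by the $e_j$, its derivative is Lipschitz and bounded below by a positive constant. Thus every phase has its own heat capacity.

Gianazza and Liao \cite{GL} estimated the modulus of continuity of $u$ for such graphs and for coefficients that are only measurable in $(x,t)$. As is customary, they assume that $u$ is a limit of solutions to regularized problems. This leaves a prior question unanswered. Does the equation determine its solution, or does the regularization pick one among many?

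The {\bf main result} is that the answer depends on $\be$. Weak solutions are unique for the graphs \eqref{Eq:beta}, but not for general coercive graphs. For the porous medium equation the answer changes at the exponent $m=2$.

\subsection{Statement of the results}
Let $p>1$ and let $\bA$ be a Carath\'eodory vector field. For a.e.\ $(x,t)$ and all values of the other variables we assume the structure conditions
\begin{equation}\label{Eq:growth}
\bA(x,t,u,\xi)\cdot\xi\ge C_o|\xi|^p,\qquad |\bA(x,t,u,\xi)|\le C_1|\xi|^{p-1},
\end{equation}
with positive constants $C_o,C_1$, together with
\begin{equation}\label{Eq:monotone}
\left\{
\begin{aligned}
&\big(\bA(x,t,u,\xi)-\bA(x,t,u,\xi')\big)\cdot(\xi-\xi')\ge0,\\
&|\bA(x,t,u,\xi)-\bA(x,t,u',\xi)|\le C_1|u-u'|\,|\xi|^{p-1}.
\end{aligned}\right.
\end{equation}
A solution is a pair $(u,v)$ with $v\in\be(u)$; see \S~\ref{S:def}. By the Cauchy--Dirichlet problem we mean \eqref{Eq:main} with
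\begin{equation}\label{Eq:CD}
u=0\ \text{ on }\pl E\times(0,T),\qquad v(\cdot,0)=v_o\in L^\infty(E).
\end{equation}
Given two solutions $(u_i,v_i)$, we write $\bA_i=\bA(x,t,u_i,Du_i)$.

\begin{theorem}[Multi-phase transitions]\label{Thm:1}
Assume \eqref{Eq:beta}, \eqref{Eq:growth} and \eqref{Eq:monotone}. Then any two bounded local weak solutions to \eqref{Eq:main} satisfy Kato's inequality
\begin{equation}\label{Eq:Kato}
\pl_t(v_1-v_2)_+\le\dvg\big(\chi_{[u_1>u_2]}(\bA_1-\bA_2)\big)\quad\text{ in }\mathcal D'(E_T).
\end{equation}
Any two bounded weak solutions to the Cauchy--Dirichlet problem satisfy
\begin{equation}\label{Eq:contraction}
\int_E(v_1-v_2)_+(x,t)\,\d x\le\int_E(v_{1,o}-v_{2,o})_+\,\d x\quad\text{ for a.e. }t\in(0,T).
\end{equation}
In particular, that problem has at most one bounded weak solution.
\end{theorem}

\begin{remark}
A bounded solution only sees a bounded part of $\be$. Hence Theorem~\ref{Thm:1} also covers infinitely many transition temperatures without accumulation point, as in \cite{GL}. Whenever the regularized problems converge to a weak solution of \eqref{Eq:CD}, that limit is the only bounded weak solution. The approximation hypothesis then excludes no solution.
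\end{remark}

The next two theorems concern linear diffusion:
\begin{equation}\label{Eq:linear}
\bA=A(x,t)Du,\qquad A=A^{T}\text{ measurable},\qquad C_oI\le A\le C_1I.
\end{equation}
With $\be(u)=|u|^{\frac1m-1}u$, equation \eqref{Eq:main} becomes the porous medium, or fast diffusion, equation
\[
\pl_tv=\dvg\big(A(x,t)D(|v|^{m-1}v)\big).
\]

\begin{theorem}[Porous media below the threshold]\label{Thm:2}
Assume \eqref{Eq:linear} and let $\be(u)=|u|^{\frac1m-1}u$ with $0<m<2$. Then all conclusions of Theorem~\ref{Thm:1} hold. The solutions may change sign.
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{Thm:3}
Let $N\ge2$ and $T>0$. Let $\be$ be one of the following:
\begin{itemize}
\item[\rm(a)] $\be(u)=|u|^{\frac1m-1}u$ with any $m>2$;
\item[\rm(b)] for any given $\eps_o\in(0,1)$, a suitable odd Lipschitz function, smooth away from the origin, with $|\be'-1|\le\eps_o$;
\item[\rm(c)] $\be(u)=u+\sum_{j\ge1}\nu_j\mathcal H_{e_j}(u)$ with suitable $e_j\downarrow0$ and summable $\nu_j>0$.
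\end{itemize}
Then there are a smooth bounded domain $E\subset\rr^N$, a matrix $A$ as in \eqref{Eq:linear} and a constant initial datum $v_o>0$ for which the Cauchy--Dirichlet problem has two different non-negative, bounded weak solutions.
\end{theorem}

\begin{remark}
The phenomenon is not tied to the boundary. By reflection, the Cauchy problem in $\rr^N$ with periodic data also has two bounded solutions, and they violate \eqref{Eq:Kato}; see Remark~\ref{Rmk:periodic}.
\end{remark}

\begin{remark}
We do not decide the borderline case $m=2$, nor the case $m>2$ in dimension $N=1$. Lateral data that depend on time are not treated.
\end{remark}

\subsection{Novelty and significance}
The weak formulation of the Stefan problem was introduced by Ole\u{\i}nik \cite{Ol} and Kamenomostskaya \cite{Ka}, who proved uniqueness by duality; see also \cite[Chapter~V, \S~9]{LSU}. That method differentiates the coefficients with respect to time. For nonlinear diffusion, Alt and Luckhaus \cite{AL} obtained a comparison principle when $\pl_tv$ is an integrable function. Otto \cite{Ot} removed this restriction by doubling the time variable, and Carrillo \cite{Ca} showed how to handle jumps of $\be$ by doubling all variables. Further developments are in \cite{CW,BP}, and an account for the porous medium equation is in \cite{Va}.

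Doubling compares the diffusion at two different instants. It is therefore used for autonomous equations, or for coefficients with some smoothness as in \cite{KO,CK}. Measurable dependence on time is known to be harmless when the equation is uniformly parabolic and depends on the unknown in a H\"older continuous way with exponent $\frac12$; see Artola \cite{Ar} and Chipot and Rodrigues \cite{CR}. This excludes latent heat, a jump of the heat capacity, and porous medium degeneracy.

The continuity theory, by contrast, is built for measurable coefficients. It contains the multi-phase results \cite{GV,GL} and the moduli of continuity in \cite{BKU,GLU}. Following DiBenedetto and Vespri \cite{DBV}, much of it is carried out under an approximation hypothesis. Its declared goal is to reach arbitrary coercive graphs.

Theorem~\ref{Thm:1} provides the uniqueness theory that matches the setting of \cite{GL}, for monotone fields and for every $p>1$. To our knowledge it is new even for two phases and $\bA=a(x,t)Du$. It does not rely on the continuity of solutions.

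Theorem~\ref{Thm:3} shows that there is no such theory for arbitrary coercive graphs. By (c), the positive distance between transition temperatures, assumed in \cite{GL} for the sake of continuity, cannot be dropped from the uniqueness theorem. By (b), uniform parabolicity does not restore uniqueness. In these cases a regularization makes a real selection among weak solutions. Finally, Theorems~\ref{Thm:2} and \ref{Thm:3}(a) locate a threshold for the porous medium equation that is absent when the coefficients do not depend on time. We know of no earlier example of non-uniqueness for bounded energy solutions under \eqref{Eq:linear}. For linear equations in which the factor of $\pl_tu$ and the conductivity are both rough, Chen and Safonov \cite{CS} found counterexamples to the classical regularity estimates.

Several ingredients come from earlier work. Regularizing $w_+$ over many scales goes back to Yamada and Watanabe \cite{YW} and is the basis of \cite{Ar,CR}. Estimates of the energy on level sets are standard since \cite{BG}, and we use them much as Le Gall \cite{LG} uses local times. The two-scale expansion of \S~\ref{S:sub} is classical \cite{BLP}, and the enhanced conductivity it produces is a form of Taylor dispersion \cite{Ta}. Akagi and Oka \cite{AO} showed that, for porous medium type equations oscillating at the parabolic scale, the homogenized matrix depends on the solution. Elliptic examples in which the dependence of the coefficients on $u$ destroys uniqueness are due to Andr\'e and Chipot \cite{AC}.

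\subsection{Definition of solution}\label{S:def}
A bounded local weak solution to \eqref{Eq:main} is a pair $u,v\in L^\infty(E_T)$ such that $u\in L^p_{\loc}(0,T;W^{1,p}_{\loc}(E))$, $v\in\be(u)$ a.e., and
\[
\iint_{E_T}\big[-v\,\pl_t\varphi+\bA(x,t,u,Du)\cdot D\varphi\big]\,\d x\d t=0\quad\text{ for all }\varphi\in C_o^\infty(E_T).
\]
It solves the Cauchy--Dirichlet problem if moreover $u\in L^p(0,T;W^{1,p}_o(E))$ and the integral above equals $\int_Ev_o\varphi(\cdot,0)\,\d x$ for all $\varphi\in C_o^\infty(E\times[0,T))$. Neither a time derivative nor an approximation is required. The letter $\gm$ denotes constants that may change from line to line.

\subsection{Structure of the proof}
For uniqueness we never compare the coefficients at different times. In \S~\ref{S:convex} we construct convex functions $G_\al$ of two variables that converge to $(X_1-X_2)_+$. They are not functions of the difference alone. They carry extra convexity in the angular direction, which absorbs the error caused by the different heat capacities of the two solutions. For the porous medium equation enough convexity is available when $|m-1|<1$.

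The latent heat is handled in \S~\ref{S:criterion}. Its time derivative is a measure. We show that \eqref{Eq:Kato} holds up to the positive part of a certain signed measure, and by symmetry also up to its negative part. These two errors are mutually singular, so there is no error at all.

For non-uniqueness we fill layers accumulating at $[x_1=0]$ with fine traveling laminates. The effective conductivity of such a laminate can be made nearly proportional to $\be'(u)^2$. In the porous medium case the profile $u=\mu x_1$ then carries a flux roughly proportional to $\mu^{\frac2m-1}$. For $m>2$ a steeper profile carries less heat. As a result, profiles with different fluxes connect the same boundary values. In \S~\ref{S:non} we turn two of them into sub-solutions, and these into two solutions.

\section{Preliminary tools}\label{S:prelim}
In this section $\bA$ satisfies \eqref{Eq:growth}, and $\be$ has the form \eqref{Eq:beta}. Of $\be_c$ we only require that it be an increasing homeomorphism of $\rr$, vanishing at $0$ and of class $C^1$ away from the $e_j$. Then $\be^{-1}$ is a continuous function. For a solution $(u,v)$ we put
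\[
V=\be_c(u),\qquad \Xi=v-V,\qquad b=\be_c'(u),\qquad \cE=\bA\cdot Du.
\]
We often use that $Du$, and hence $\bA$, vanishes a.e.\ on each level set of $u$.

Two cases are treated together.
\begin{itemize}
\item In the \emph{local case}, $\cQ=E_T$. A function $\z\ge0$ is \emph{admissible} if $\z\in C_o^\infty(\cQ)$.
\item In the \emph{Dirichlet case}, $\cQ=E\times(-\infty,T)$. For $t<0$ we set $v=v_o$ and $u=\be^{-1}(v_o)$, and we replace $\bA$ and every term containing $Du$ by zero. A function $\z\ge0$ is \emph{admissible} if $\z\in C_o^\infty(\rr^N\times(-\infty,T))$.
\end{itemize}
In both cases $\pl_tv=\dvg\bA$ in $\cQ$. Double integrals are taken over $\cQ$, and $M$ is a bound for $|u|$ there. For small $h>0$ let
\[
\pl_t^hf(t)=\frac{f(t)-f(t-h)}h,\qquad [f]_h(t)=\frac1h\int_{t-h}^tf(s)\,\d s.
\]
The equation gives
\begin{equation}\label{Eq:discrete}
\iint\z\psi\,\pl_t^hv=-\iint[\bA]_h\cdot D(\z\psi)
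\end{equation}
for admissible $\z$ and bounded $\psi\in L^p_{\loc}(0,T;W^{1,p}_{\loc}(E))$. In the Dirichlet case we require $\psi\in L^p(0,T';W^{1,p}_o(E))$ for all $T'<T$; the times $t<0$ contribute to neither side.

\subsection{Energy estimates}
\begin{lemma}\label{Lm:energy}
For every admissible $\z$ there is a constant $\gm$ such that
\begin{equation}\label{Eq:level}
\iint\z f(u)\,\cE\le\gm\int_{-M}^Mf(s)\,\d s\quad\text{ for all Borel functions }f\ge0.
\end{equation}
Moreover, $\pl_t\Xi$ is a Radon measure in $\cQ$, and $\int_\cQ\z\,\d|\pl_t\Xi|<\infty$.
\end{lemma}
\begin{proof}
Let $\eta$ be Lipschitz and non-decreasing with $\eta(0)=0$, and let $B_\eta(v)=\int_0^v\eta(\be^{-1}(\sigma))\,\d\sigma$. Since $B_\eta$ is convex, $\eta(u)\pl_t^hv\ge\pl_t^hB_\eta(v)$. Taking $\psi=\eta(u)$ in \eqref{Eq:discrete} and letting $h\to0$ yields
\[
0\le\iint\z\eta'(u)\cE\le\iint\big[B_\eta(v)\pl_t\z-\eta(u)\bA\cdot D\z\big]=:\Lambda_\eta(\z).
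\]
The right-hand side is at most $\gm\sup_{[-M,M]}|\eta|$. This gives \eqref{Eq:level} for bounded $f=\eta'$, and then for all $f$ by monotone convergence.

By dominated convergence, $\Lambda_\eta$ is still a non-negative functional when $\eta$ is $\chi_{(e_j,\infty)}$ or $\chi_{[e_j,\infty)}$, with its value at $0$ subtracted. These two functionals are therefore Radon measures, in the Dirichlet case on $\rr^N\times(-\infty,T)$. Inside $\cQ$ the subtracted constants play no role, because $\pl_tv=\dvg\bA$. Since $\bA=0$ a.e.\ on $[u=e_j]$, the two measures differ in $\cQ$ by
\[
\pl_t\int_0^v\chi_{[\be^{-1}(\sigma)=e_j]}\,\d\sigma .
\]
The sum of these distributions over $j$ is $\pl_t\Xi$.
\end{proof}

\subsection{A family of convex functions}\label{S:convex}
For $X=(X_1,X_2)\in\rr^2$ write
\[
w=X_1-X_2,\qquad \lm=\ln|X_1/X_2|,\qquad \ee=(1,-1),\qquad X^\perp=(X_2,-X_1).
\]
The axes cut the half-plane $[w>0]$ into the open sectors
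\[
S_+=[X_1>X_2>0],\qquad S_o=[X_1>0>X_2],\qquad S_-=[0>X_1>X_2].
\]
On each sector let $\tau$ be a continuous function of $|\lm|$, the same on $S_+$ and $S_-$, such that
\[
0\le\tau\le\min\{1,Ke^{-\kappa|\lm|}\}\quad\text{ for some }K,\kappa>0.
\]
Define $F$ on each sector as the function that is homogeneous of degree one, vanishes on the two boundary rays, and satisfies
\begin{equation}\label{Eq:F}
wD^2F=\frac{\tau}{|X_1X_2|}\,X^\perp\otimes X^\perp .
\end{equation}
Explicitly, $F=X_1\phi(r)$ with $r=X_2/X_1$ on $S_+$, and $F=w\phi(r)$ with $r=-X_2/w$ on $S_o$. In either case
\[
\phi''=\frac{\tau}{r(1-r)}\ \text{ in }(0,1),\qquad\phi(0)=\phi(1)=0.
\]
On $S_-$ we have $F(X)=F(-X_2,-X_1)$.

Let $c_j=\be_c(e_j)$ and $\mathbf c_j=(c_j,c_j)$. On $[w>0]$ set $\Phi=w^{-1}\sum_jF(X-\mathbf c_j)$. For $\al\in(0,1)$ define
\[
G_\al=w_+^{1+\al}e^{\al\Phi}+C_*\al\sum_{j}\big(|X_1-c_j|+|X_2-c_j|\big),\qquad g_\al=\min\big\{1,w_+^\al e^{\al\Phi}\big\}.
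\]
We work on a fixed square that contains $\be_c([-M,M])^2$ in its interior.

\begin{lemma}\label{Lm:G}
For suitable $C_*$ and $\gm$ independent of $\al$, the following hold on this square.
\begin{itemize}
\item[\rm(i)] We have $\Phi\le0$, the function $g_\al$ is continuous, and $|DG_\al-g_\al\ee|\le\gm\al$ a.e. As $\al\to0$, $G_\al\to w_+$ and $g_\al\to\chi_{[w>0]}$ pointwise.
\item[\rm(ii)] Away from the lines $[w=0]$ and $[X_i=c_j]$, the function $G_\al$ is $C^2$. Its Hessian is zero for $w<0$, and for $w>0$
\begin{equation}\label{Eq:Hessian}
D^2G_\al=\al w^{\al-1}e^{\al\Phi}\big(\widehat H+P\big),\qquad \widehat H=\ee\otimes\ee+\sum_jwD^2F(X-\mathbf c_j),
\end{equation}
where $0\le P\le\gm\al I$.
\item[\rm(iii)] The singular part of the distributional Hessian is a diagonal matrix of non-negative measures. In particular, $G_\al$ is convex.
\end{itemize}
\end{lemma}
\begin{proof}
Since $\phi$ is convex, $F\le0$. We claim that $|D(F/w)|\le\gm/w$.

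On $S_o$ we have $F/w=\phi(r)$, where $\phi''$ is integrable and $|Dr|\le\gm/w$. On $S_+$ we have $F/w=\phi(r)/(1-r)$, and
\[
\Big|\frac{\d}{\d r}\frac{\phi(r)}{1-r}\Big|=\frac1{(1-r)^2}\int_r^1\frac{\tau}{r'}\,\d r'\le\frac{\gm}{1-r},\qquad |Dr|\le\frac\gm{X_1}=\gm\frac{1-r}{w}.
\]
This proves the claim. It also shows that $F/w$ is $C^1$ up to the axes from either side. It vanishes there, so $\Phi$ is continuous on $[w>0]$.

Put $\Psi=\ln w+\Phi$, so that $|D\Psi|\le\gm/w$. The first term of $G_\al$ is $we^{\al\Psi}$, and
\begin{align*}
D(we^{\al\Psi})&=e^{\al\Psi}(\ee+\al wD\Psi),\\
D^2(we^{\al\Psi})&=\al e^{\al\Psi}\big(D^2(w\Psi)+\al w\,D\Psi\otimes D\Psi\big).
\end{align*}
Since $e^{\al\Psi}\le w^\al\le1+\gm\al$ and $wD^2(w\Psi)=\widehat H$, this gives (i) and (ii).

The gradient of $we^{\al\Psi}$ tends to zero as $w\downarrow0$, so the diagonal carries no singular part. Across a line $[X_i=c_j]$ the tangential derivative is continuous, and the normal derivative jumps by at most $\gm\al$. For $C_*\ge\gm$ the last term of $G_\al$ makes each jump non-negative.
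\end{proof}

Let $G_{\al,\dl}$ be a standard mollification of $G_\al$ at scale $\dl$, minus the linear function that makes its gradient vanish at the origin. It is smooth and convex. Since $g_\al$ is continuous and $g_\al(0)=0$,
\begin{equation}\label{Eq:grad}
|DG_{\al,\dl}-g_\al\ee|\le\gm\al\quad\text{ for }\dl\text{ small, depending on }\al.
\end{equation}
We also recall that the mollifications of $|w|^{\al-1}$ and of $|X-\mathbf c_j|^{\al-1}$ are bounded by $\gm(\al)$ times the same functions.

\subsection{A criterion for Kato's inequality}\label{S:criterion}
Let $(u_1,v_1)$ and $(u_2,v_2)$ be two solutions. From now on, functions of $X$ are evaluated at $X=(V_1,V_2)$. Let $\mathcal G$ be the subset of $E_T$ where $u_1\ne u_2$ and neither $u_1$ nor $u_2$ equals an $e_j$. For a symmetric $2\times2$ matrix $H$ define
\[
\cD[H]=\sum_{i,k=1}^2H_{ik}\,DV_k\cdot\bA_i,\qquad \Sigma=|Du_1|^p+|Du_2|^p .
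\]

\begin{proposition}\label{Prop:criterion}
Suppose $\z DV_i\in L^p(E_T)$ for every admissible $\z$. Suppose also that, for all small $\al$ and for both orderings of the two solutions, the following hold a.e.\ on $\mathcal G$:
\begin{itemize}
\item[\rm(I)] $\cD[D^2G_{\al,\dl}]\ge-\mathcal M_\al$, where $\mathcal M_\al$ is independent of $\dl$ and $\z\mathcal M_\al$ is integrable for every admissible $\z$;
\item[\rm(II)] $\cD[D^2G_\al]\ge-\gm\al\Sigma$, with $\gm$ independent of $\al$.
\end{itemize}
Then for every admissible $\z$,
\[
\cK(\z):=\iint\big[(v_1-v_2)_+\pl_t\z-\chi_{[u_1>u_2]}(\bA_1-\bA_2)\cdot D\z\big]\ge0.
\]
\end{proposition}
In the local case this is \eqref{Eq:Kato}. In the Dirichlet case, taking $\z=\z(t)$ on $E$ gives \eqref{Eq:contraction}.

\begin{proof}
\emph{Step 1: the dissipation.} Outside $\mathcal G$ we have $\cD[D^2G_{\al,\dl}]\ge0$ a.e., by convexity. Indeed, where $u_1=u_2$ the gradients and the fluxes of the two solutions agree. Where $u_i=e_j$, both $DV_i$ and $\bA_i$ vanish. On $\mathcal G$ we have $D^2G_{\al,\dl}\to D^2G_\al$ pointwise as $\dl\to0$. By (I), (II) and Fatou's lemma,
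\begin{equation}\label{Eq:Fatou}
\liminf_{\dl\to0}\iint\z\,\cD[D^2G_{\al,\dl}]\ge-\gm\al .
\end{equation}

\emph{Step 2: the latent heat.} Put $Z=\Xi_1-\Xi_2$. Then $Z\ge0$ where $u_1>u_2$ and $Z\le0$ where $u_1<u_2$. Hence $(v_1-v_2)_+=w_++Z_+$. We claim that
\begin{equation}\label{Eq:sign}
g_\al\,\pl_t^hZ\ge\pl_t^h(Z_+)-(\pl_t^hZ)_+ .
\end{equation}
Where $g_\al=0$ this is clear. Where $g_\al>0$ we have $u_1>u_2$, so $Z\ge0$ and $\pl_t^h(Z_+)\le\pl_t^hZ$. The claim follows because $(1-g_\al)\pl_t^hZ\le(\pl_t^hZ)_+$.

\emph{Step 3: the inequality up to an error.} Let $G=G_{\al,\dl}$ and $\psi_i=\pl_iG(V_1,V_2)$. By convexity, \eqref{Eq:grad} and \eqref{Eq:sign},
\[
\psi_1\pl_t^hv_1+\psi_2\pl_t^hv_2\ge\pl_t^h(G+Z_+)-(\pl_t^hZ)_+-\gm\al\big(|\pl_t^h\Xi_1|+|\pl_t^h\Xi_2|\big).
\]
Since $DG(0)=0$, we may use $\psi_i$ in \eqref{Eq:discrete} for the $i$-th solution, also in the Dirichlet case. We add the two identities and let $h\to0$. The quotients $\pl_t^h\Xi_i$ are time averages of the measures $\pl_t\Xi_i$, so Lemma~\ref{Lm:energy} gives
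\[
\iint\big[(G+Z_+)\pl_t\z-(\psi_1\bA_1+\psi_2\bA_2)\cdot D\z\big]\ge\iint\z\,\cD[D^2G]-\int_\cQ\z\,\d(\pl_tZ)_+-\gm\al .
\]
Let $\dl\to0$ and then $\al\to0$. By \eqref{Eq:grad}, \eqref{Eq:Fatou} and Lemma~\ref{Lm:G}(i),
\begin{equation}\label{Eq:plus}
\cK(\z)\ge-\int_\cQ\z\,\d(\pl_tZ)_+ .
\end{equation}

\emph{Step 4: removing the error.} Suppose $\z$ has compact support in $\cQ$. Then $\cK(\z)$ does not change when the two solutions are exchanged, because $\pl_t(v_1-v_2)=\dvg(\bA_1-\bA_2)$ and $\bA_1=\bA_2$ a.e.\ on $[u_1=u_2]$. The exchange turns $Z$ into $-Z$. So for such $\z$, inequality \eqref{Eq:plus} also holds with $(\pl_tZ)_-$ in place of $(\pl_tZ)_+$.

Now let $\z$ be any admissible function, and let $\vartheta\in C_o^\infty(\cQ)$ with $0\le\vartheta\le1$. Then
\[
\cK(\z)=\cK((1-\vartheta)\z)+\cK(\vartheta\z)\ge-\int_\cQ(1-\vartheta)\z\,\d(\pl_tZ)_+-\int_\cQ\vartheta\z\,\d(\pl_tZ)_- .
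\]
The measures $\z(\pl_tZ)_\pm$ are finite and mutually singular. Hence $\vartheta$ can be chosen to make both integrals arbitrarily small.
\end{proof}

\section{Proof of Theorem~\ref{Thm:1}}
Here $\gm^{-1}\le b_i\le\gm$, so $DV_i=b_iDu_i$ has the required integrability. In \S~\ref{S:convex} we take
\[
\tau=0\ \text{ on }S_\pm,\qquad \tau=\min\{1,Ke^{-|\lm|}\}\ \text{ on }S_o,
\]
with $K>1$ to be chosen. Then $F$ vanishes outside $S_o$, and $|wD^2F|\le\gm K$.

By \eqref{Eq:growth}, $|\cD[H]|\le\gm|H|\Sigma$ for all $H$, and $\cD[H]\ge0$ if $H$ is diagonal and non-negative. If no $e_j$ lies between $u_1$ and $u_2$, then $|b_1-b_2|+|u_1-u_2|\le\gm|w|$. In that case \eqref{Eq:monotone} gives
\begin{equation}\label{Eq:same}
\begin{aligned}
\cD[\ee\otimes\ee]&=b_1(Du_1-Du_2)\cdot(\bA_1-\bA_2)+(b_1-b_2)Du_2\cdot(\bA_1-\bA_2)\\
&\ge-\gm|w|\Sigma .
\end{aligned}
\end{equation}

\subsection{The pointwise bound}
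We verify (II). We may assume $w>0$, and we count the levels $e_j$ between $u_2$ and $u_1$.

If there is none, then $G_\al$ equals $w^{1+\al}$ plus an affine function near $(V_1,V_2)$. So (II) follows from \eqref{Eq:same}.

If there are two or more, then $w\ge\gm^{-1}$. By \eqref{Eq:Hessian}, $|D^2G_\al|\le\gm\al$, and (II) follows again.

Suppose there is exactly one, say $e_j$, and let $\lm$ be computed at $X-\mathbf c_j$. By \eqref{Eq:F},
\[
\widehat H_{11}=1+\tau e^{-\lm},\qquad\widehat H_{22}=1+\tau e^{\lm},\qquad\widehat H_{12}=\tau-1 .
\]
For $|\lm|\le\ln K$ this matrix is diagonal with entries at least $1$. For $\lm>\ln K$ we have $\widehat H_{11}\ge1$, $\widehat H_{22}=1+K$ and $|\widehat H_{12}|\le1$. Therefore
\[
\cD[\widehat H]\ge\gm^{-1}\big(|Du_1|^p+K|Du_2|^p\big)-\gm\big(|Du_1||Du_2|^{p-1}+|Du_2||Du_1|^{p-1}\big),
\]
with $\gm$ independent of $K$. The case $\lm<-\ln K$ is symmetric. By Young's inequality we can fix $K$ so that $\cD[\widehat H]\ge\gm^{-1}\Sigma$ in all three ranges. Since $|P|\le\gm\al$, we obtain $\cD[D^2G_\al]\ge0$ for small $\al$.

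\subsection{The integrable bound}
We verify (I); here constants may depend on $\al$. Put
\[
\rho=\sum_j|X-\mathbf c_j|^{\al-1}.
\]
Consider the Hessian of $G_\al-w_+^{1+\al}$. Its absolutely continuous part is supported in the quadrants $\mathbf c_j+S_o$, where $w$ is comparable to $|X-\mathbf c_j|$. By \eqref{Eq:Hessian} this part is bounded by $\gm\rho$. The singular part is diagonal and non-negative. After mollification,
\[
D^2G_{\al,\dl}=k_\dl\,\ee\otimes\ee+H'+H'',
\]
where $0\le k_\dl\le\gm|w|^{\al-1}$, the matrix $H'$ is diagonal and non-negative, and $|H''|\le\gm\rho$.

If no $e_j$ lies between $u_1$ and $u_2$, we estimate the first term by \eqref{Eq:same}. Otherwise $|w|^{\al-1}\le\gm\rho$. In both cases
\[
\cD[D^2G_{\al,\dl}]\ge-\gm(1+\rho)\Sigma\ge-\gm\sum_{i=1}^2\Big(1+\sum_j|u_i-e_j|^{\al-1}\Big)\cE_i .
\]
By \eqref{Eq:level}, the right-hand side is integrable against $\z$. Proposition~\ref{Prop:criterion} now yields Theorem~\ref{Thm:1}. \qed

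\section{Proof of Theorem~\ref{Thm:2}}
We apply \S~\ref{S:prelim} with $p=2$, $\be_c=\be$, and the single level $e_1=0$ with $\nu_1=0$. Then
\[
b_i=\tfrac1m|V_i|^{1-m},\qquad |\ln(b_1/b_2)|=s|\lm|,\qquad\text{ where }s:=|m-1|<1 .
\]
Since $m<2$, the function $\be'(u)^2=m^{-2}|u|^{\frac2m-2}$ is integrable near $0$. By \eqref{Eq:level} and truncation, $V_i$ has the weak gradient $b_iDu_i$, with the required square integrability. In \S~\ref{S:convex} we take
\[
\tau=e^{-\kappa|\lm|}\ \text{ on all three sectors},\qquad\kappa=\tfrac12(1-s).
\]
As $A$ is symmetric, we have on $\mathcal G$
\begin{equation}\label{Eq:form}
\cD[H]\ge H_{11}b_1\cE_1+H_{22}b_2\cE_2-|H_{12}|(b_1+b_2)\sqrt{\cE_1\cE_2}.
\end{equation}

\subsection{The pointwise bound}
Let $H\ge0$. The right-hand side of \eqref{Eq:form} is non-negative if $4H_{11}H_{22}b_1b_2\ge H_{12}^2(b_1+b_2)^2$. This condition is the same as
\begin{equation}\label{Eq:det}
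\det H\ge H_{12}^2\sinh^2(s\lm/2).
\end{equation}
We check it for $H=\widehat H+P$. By \eqref{Eq:F}, and since $P\ge0$,
\[
\det H\ge\det\widehat H=\frac{\tau w^2}{|V_1V_2|}\ge4\tau\sinh^2(\lm/2),\qquad |H_{12}|\le(1+\gm\al)(1+\tau).
\]
Moreover $(1+\tau)^2=4\tau\cosh^2(\kappa\lm/2)$. So \eqref{Eq:det} holds provided that
\[
(1+\gm\al)\sinh(sy)\cosh(\kappa y)\le\sinh y\quad\text{ for all }y\ge0.
\]
Now $s+\kappa<1$, and
\[
\sinh(sy)\cosh(\kappa y)\le\sinh((s+\kappa)y)\le(s+\kappa)\sinh y .
\]
Hence $\cD[D^2G_\al]\ge0$ for small $\al$, which is (II).

\subsection{The integrable bound}
Let $\al\le1-s$ and $H=D^2G_{\al,\dl}$. By Lemma~\ref{Lm:G}, the mixed derivative of $G_\al$ has no singular part and is bounded by $\gm|w|^{\al-1}$. So $|H_{12}|\le\gm|w|^{\al-1}$. Since $H\ge0$, inequality \eqref{Eq:form} gives
\[
\cD[H]\ge-\gm|w|^{\al-1}\big(\sqrt{b_1}-\sqrt{b_2}\big)^2\sqrt{\cE_1\cE_2}.
\]
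Suppose for instance that $r=|V_2/V_1|\le1$. Then $|w|\ge(1-r)|V_1|$, and
\[
\big(\sqrt{b_1}-\sqrt{b_2}\big)^2=\sqrt{b_1b_2}\;r^{-\frac s2}(1-r^{\frac s2})^2\le\sqrt{b_1b_2}\;r^{\frac{\al-1}2}(1-r).
\]
Consequently
\[
\cD[H]\ge-\gm|V_1V_2|^{\frac{\al-1}2}\sqrt{b_1\cE_1\,b_2\cE_2}\ge-\gm\sum_{i=1}^2|V_i|^{\al-1}b_i\cE_i .
\]
The function $|\be|^{\al-1}\be'$ is integrable near $0$, so (I) follows from \eqref{Eq:level}. Proposition~\ref{Prop:criterion} yields Theorem~\ref{Thm:2}. \qed

\section{Proof of Theorem~\ref{Thm:3}}\label{S:non}
We construct the example on a slab $(0,2L)\times\TT^{N-1}$, where $\TT=\rr/2\pi\mathbb Z$, and for one value of $T$. Any other $T$ is reached by multiplying $A$ by a constant.

To pass to a domain of $\rr^N$, embed $\TT^{N-1}$ in $\rr^N$ and reparametrize the normal coordinate of a thin collar so that the Jacobian is constant. This gives a diffeomorphism of the closed slab onto the closure of a smooth bounded domain. Having constant Jacobian, it preserves the form of \eqref{Eq:main} and \eqref{Eq:linear}.

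\subsection{The effective conductivity}
Let $\be_*$ be odd, and smooth on $(0,\infty)$ with $b:=\be_*'>0$. Assume that for some $\theta>1$ and $q\in(0,1]$,
\begin{equation}\label{Eq:star}
\be_*(\theta s)=\theta^q\be_*(s),\qquad 2\int_{1/\theta}^1\Big(\frac{b'}{b}\Big)_-\d s>\ln\theta .
\end{equation}
The three cases of the theorem are obtained as follows.
\begin{itemize}
\item[(a)] Take $\be_*=\be$, $q=1/m$ and any $\theta$. The inequality in \eqref{Eq:star} reads $2(1-q)>1$, that is, $m>2$.
\item[(b)] Take $\be=\be_*$ with $q=1$ and $b(s)=1+\eps_o\cos(2\pi\ln s/\ln\theta)$. The inequality holds when $\ln\theta<2\ln\frac{1+\eps_o}{1-\eps_o}$.
\item[(c)] Take for $\be_*$ a multiple of the function in (b), such that $b\ge2$. The graph $\be$ will be a staircase approximation of $\be_*$, chosen in \S~\ref{S:stairs}.
\end{itemize}

For $j\ge0$ define the layer $I_j=[\theta^{-j-1},\theta^{-j}]$, and put
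\[
\om_j=\om_o\theta^{j(q-1)},\qquad g_j(s)=\frac{\om_j^2b(s)^2}{1+\om_j^2b(s)^2}.
\]
Then $g_j(s)=g_0(\theta^js)$, and $g_0'/g_0\to2b'/b$ uniformly on $I_0$ as $\om_o\to0$. By \eqref{Eq:star} we can fix a small $\om_o>0$ and a function $\sigma$ with $\sqrt\sigma\in C_o^\infty(1/\theta,1)$ and $0\le\sigma<1$, such that
\begin{equation}\label{Eq:gain}
\ln\theta+\int_{1/\theta}^1\sigma\,\frac{g_0'}{g_0}\,\d s<0 .
\end{equation}
Extend $\sigma$ to $(0,1]$ by $\sigma(x/\theta)=\sigma(x)$. For $x\in I_j$ and $s>0$ set
\[
K(x)=\sqrt{\frac{2\sigma(x)}{g_j(x)}},\qquad \mathcal A(x,s)=1-\sigma(x)+\sigma(x)\frac{g_j(s)}{g_j(x)}.
\]
Both functions are smooth and invariant under dilation of their arguments by $1/\theta$. In particular $K$ is bounded. Note also that $\mathcal A(x,x)=1$.

\begin{lemma}\label{Lm:ODE}
There is $\eps\in(0,\frac15)$ such that, for $J\in\{1,1+4\eps\}$, the solution of
\begin{equation}\label{Eq:ODE}
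\mathcal A(x,U)U'=J+\eps x,\qquad U(1)=1,
\end{equation}
exists on $(0,1]$ and satisfies $\frac12x\le U(x)\le2x$.
\end{lemma}
\begin{proof}
In the variables $z=U/x$ and $y=-\ln x$ the equation reads
\[
\frac{\d z}{\d y}=z-\frac{J+\eps e^{-y}}{\mathcal A(x,xz)},\qquad z(0)=1 .
\]
The denominator is periodic in $y$ with period $\ln\theta$. For $\eps=0$ and $J=1$, the constant $z=1$ is a solution. The linearized equation has the coefficient $1+x\sigma g_j'/g_j$, whose integral over a period is negative by \eqref{Eq:gain}. So the period map sends a small closed interval around $1$ into its interior.

The numerator differs from $1$ by at most $5\eps$. Hence, for small $\eps$, the solution map over each period still sends this interval into itself. If the interval is small enough, $z$ stays in $[\frac12,2]$ during each period.
\end{proof}
We thus have two increasing profiles with the same boundary values and different fluxes. We fix $\eps$. Every choice below is made for both values of $J$ at once.

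\subsection{Sub-solutions in the layers}\label{S:sub}
Let $\dl_j$ be reciprocals of integers, to be chosen. For $x_1\in I_j$ put
\[
y=\frac{x_2}{\dl_j}+\frac{\om_jt}{\dl_j^2},\qquad k=K(x_1)\cos y,
\]
and define the symmetric matrix $A$ by
\begin{equation}\label{Eq:A}
A\xi\cdot\xi=(1-\sigma(x_1))\xi_1^2+(k\xi_1+\xi_2)^2+\xi_3^2+\dots+\xi_N^2 .
\end{equation}
It satisfies \eqref{Eq:linear} with constants independent of the $\dl_j$. It is smooth for $0<x_1\le1$, and it is the identity near each plane $[x_1=\theta^{-j}]$.

\begin{lemma}\label{Lm:sub}
If each $\dl_j$ is small enough, then for each of the two profiles $U$ there is a smooth function $W$ on $(0,1]\times\TT^{N-1}\times\rr$ such that
\begin{equation}\label{Eq:strict}
\dvg(ADW)-\pl_t\be_*(W)\ge\tfrac12\eps,\qquad \pl_{x_1}W>0,\qquad\tfrac14x_1\le W\le\min\{1,4x_1\}.
\end{equation}
Moreover, $W=U(x_1)$ for $x_1$ outside the support of $\sigma$.
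\end{lemma}
\begin{proof}
Fix $j$ and drop the index. We look for
\[
W=U(x_1)+\dl N_1(x_1,y)+\dl^2N_2(x_1,y),
\]
with $N_1,N_2$ smooth and $2\pi$-periodic in $y$. Write $\Lambda=\om b(U)$ and
\[
\mathcal F=(1-\sigma+k^2)U'+k\,\pl_yN_1 .
\]
Treating $x_1$ and $y$ as independent variables, we compute
\begin{align*}
\dvg(ADW)&=\frac1\dl\pl_y\big(kU'+\pl_yN_1\big)+\pl_{x_1}\mathcal F+\pl_y\big(k\,\pl_{x_1}N_1+\pl_yN_2\big)+O(\dl),\\
\pl_t\be_*(W)&=\frac1\dl\Lambda\,\pl_yN_1+\om b'(U)N_1\pl_yN_1+\Lambda\,\pl_yN_2+O(\dl).
\end{align*}
The terms of order $1/\dl$ agree if $\Lambda N_1-\pl_yN_1=kU'$. So we take
\[
N_1=KU'\,\frac{\Lambda\cos y-\sin y}{1+\Lambda^2}.
\]
The mean of $\mathcal F$ over $y$ is then
\[
\langle\mathcal F\rangle=\Big(1-\sigma+\frac{K^2}2\frac{\Lambda^2}{1+\Lambda^2}\Big)U'=\mathcal A(x_1,U)U'=J+\eps x_1 .
\]
Next, let $N_2$ be the solution with zero mean of
\[
\Lambda\,\pl_yN_2-\pl_y^2N_2=\pl_{x_1}\big(\mathcal F-\langle\mathcal F\rangle\big)+\pl_y\big(k\,\pl_{x_1}N_1\big)-\om b'(U)N_1\pl_yN_1 .
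\]
It exists, because the right-hand side is a trigonometric polynomial in $y$ with zero mean. Both $N_1$ and $N_2$ vanish outside the support of $\sigma$. With these choices,
\[
\dvg(ADW)-\pl_t\be_*(W)=\pl_{x_1}\langle\mathcal F\rangle+O(\dl)=\eps+O(\dl).
\]
On the support of $\sigma$ we have $U'>0$ and $U<1$. So \eqref{Eq:strict} holds in this layer for small $\dl$. Since $W=U$ near the ends of each layer, the pieces fit together smoothly.
\end{proof}
We now fix the $\dl_j$. In cases (a) and (b), we set $\underline u=W$ and $\underline v=\be(W)$.

\subsection{Accumulating transition temperatures}\label{S:stairs}
Consider case (c). Let $1=e_o>e_1>e_2>\dots$ tend to $0$, and let $m_i$ be the mean of the strictly increasing function $\be_*(s)-s$ over $(e_{i+1},e_i)$. Define
\[
\be(s)=s+\sum_{i\ge1}(m_{i-1}-m_i)\mathcal H_{e_i}(s),\qquad R(s)=\int_0^s(\be-\be_*)\,\d s' .
\]
This graph has the form stated in (c), and $\be(s)=s+m_i$ on $(e_{i+1},e_i)$. Hence $R(e_i)=0$ for all $i$. On $(e_{i+1},e_i)$ we have $|R'|\le\gm(e_i-e_{i+1})$.

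Let $\eta_j$ be the supremum of $|R'|$ over the partition intervals that meet $[\frac14\theta^{-j-1},4\theta^{-j}]$. By choosing the partition fine enough, we can make all the $\eta_j$ smaller than any prescribed positive numbers. Set
\[
\varphi=\frac{\pl_tW}{ADW\cdot DW},\qquad\underline u=W+R(W)\varphi,\qquad\underline v=\be_*(W)+R'(W)+R(W)\varphi .
\]
The function $\varphi$ is smooth, bounded on each layer, and zero outside the support of $\sigma$. In the $j$-th layer, $|R(W)|$ is at most $\eta_j$ times the distance from $W$ to the set $\{e_i\}$. For small $\eta_j$, therefore, $\underline u$ lies in the same partition interval as $W$. It follows that $\underline v=\be(\underline u)$ outside the null sets $[W=e_i]$.

The definition of $\varphi$ gives
\[
\varphi\,ADW\cdot D[f(W)]=\pl_t[f(W)]
\]
for smooth $f$. By approximation this also holds for $f=R'$, in the sense of distributions. So the terms with second derivatives of $R$ cancel in $\dvg(AD\underline u)-\pl_t\underline v$. All other terms involving $R$ are products of $R(W)$ or $R'(W)$ with functions that are bounded on the layer and independent of the partition. Thus, in the $j$-th layer,
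\[
\dvg(AD\underline u)-\pl_t\underline v\ge\tfrac12\eps-\gm_j\eta_j .
\]
We fix the partition so that this is non-negative for all $j$.

In all three cases we now have a sub-solution $(\underline u,\underline v)$ for $0<x_1<1$. It satisfies $0<\underline u\le1$, and $\underline u=U(x_1)$ outside the support of $\sigma$. Moreover, $\be$ is smooth on $(1,\infty)$, and its slope on $[0,2]$ is at least some $b_o>0$.

\subsection{Completing the slab}
Fix $h\in(0,1)$ such that $\sigma=0$ on $[1-h,1]$. Then choose, in this order,
\[
T=\frac{\be(2)}\eps,\qquad\mu=\tfrac12\eps h\,e^{-T/b_o},\qquad L=1+\frac{\pi}{2\mu}.
\]
For $1<x_1\le L$ we put
\[
A=\mu^{-2}I,\qquad\underline u=1+\eps h\,e^{-t/b_o}\sin\big(\mu(x_1-1)\big),\qquad\underline v=\be(\underline u).
\]
In this region $\underline u$ decreases in time, so
\[
\pl_t\underline v\le b_o\pl_t\underline u=-(\underline u-1)=\dvg(AD\underline u).
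\]
At $x_1=1$ the function $\underline u$ is continuous. Its flux $(AD\underline u)_1$ jumps upwards there, from $J+\eps<2$ to $\mu^{-1}\eps he^{-t/b_o}\ge2$. At $x_1=L$ the flux vanishes.

We reflect $A$ and $(\underline u,\underline v)$ evenly across $[x_1=L]$. The result is a weak sub-solution in $E_T$, where $E=(0,2L)\times\TT^{N-1}$. It lies below the constant initial data
\[
u_o=1+\eps h,\qquad v_o=\be(u_o).
\]
Neither $E$ nor $A$ nor $v_o$ depends on $J$.

\subsection{Construction of two solutions}
Fix one of the two values of $J$. Let $x_n=\theta^{-n}$ and $E_n=(x_n,2L-x_n)\times\TT^{N-1}$.

\emph{Approximation.} There is a weak solution $(u_n,v_n)$ in $E_n\times(0,T)$ with initial datum $v_o$ and constant lateral value $U(x_n)$, such that
\begin{equation}\label{Eq:bounds}
U(x_n)\le u_n\le u_o,\qquad\iint|Du_n|^2\,\d x\d t\le\gm,
\end{equation}
with $\gm$ independent of $n$. Indeed, if $\be$ is smooth on $[U(x_n),u_o]$, the equation is uniformly parabolic. Existence then follows from the linear theory and Schauder's fixed point theorem. The bounds follow from the maximum principle and from testing with $u_n-U(x_n)$.

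In case (c) we smooth the finitely many jumps in this range and pass to the limit, using the following standard fact. Under \eqref{Eq:bounds}, along a subsequence, the temperatures converge weakly in $L^2(0,T;W^{1,2})$. By the Aubin--Lions lemma the enthalpies converge strongly in $L^2(0,T;W^{-1,2}_{\loc})$. Their products therefore converge as distributions, and maximal monotonicity gives $v\in\be(u)$ for the limits.

\emph{Comparison.} We claim that $u_n\ge\underline u$. On $E_n$ the matrix $A$ is Lipschitz in $t$, so the classical duality argument applies. We recall it.

Write $\underline u-u_n=a\,(\underline v-v_n)$ with $0\le a\le1/b_o$. This difference vanishes on the lateral boundary. Choose smooth, uniformly bounded $a_i\ge1/i$ with $\|a_i-a\|_2\le\gm/i$. Put $\mathcal L=\dvg(AD\,\cdot)$. Given $0\le f\in C_o^\infty(E_n\times(0,T))$, let $\phi_i\ge0$ solve
\[
\pl_t\phi_i+a_i\mathcal L\phi_i=-f,
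\]
with zero lateral and final data. Multiplying by $\mathcal L\phi_i$, and using the bound on $\pl_tA$ and Gronwall's inequality, we get $\|\sqrt{a_i}\,\mathcal L\phi_i\|_2\le\gm(n,f)$. Using $\phi_i$ as a test function then gives
\[
\iint(\underline v-v_n)f\le\iint(\underline v-v_n)(a-a_i)\mathcal L\phi_i\le\gm(n,f)\Big\|\frac{a-a_i}{\sqrt{a_i}}\Big\|_2\longrightarrow0 .
\]
So $\underline v\le v_n$, and the claim follows.

\emph{The flux.} For a function $u$, let $\bar u(x_1)$ be its average over $\TT^{N-1}\times(0,T)$, and define
\[
\mathcal J(u)=\frac{\bar u(1)-\bar u(1-h)}h .
\]
On $[1-h,1]$ we have $\underline u=U$ and $U'\le J+\eps$. Together with $u_n\le1+\eps h$, this gives
\[
\mathcal J(u_n)\le\frac{1+\eps h-U(1-h)}h\le J+2\eps .
\]

For a lower bound, choose $h_n>0$ such that $\sigma=0$ on $[x_n,x_n+h_n]$. On this interval $\underline u=U$ and $U'\ge J$. Test the equation with the piecewise linear function of $x_1$ that vanishes outside $(x_n,1)$ and equals $1$ on $[x_n+h_n,1-h]$. Its gradient is supported where $A=I$, and $0\le v_n\le\be(2)$. Hence
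\begin{align*}
\mathcal J(u_n)&\ge\frac{\bar u_n(x_n+h_n)-\bar u_n(x_n)}{h_n}-\frac{\be(2)}T\\
&\ge\frac{U(x_n+h_n)-U(x_n)}{h_n}-\eps\ge J-\eps .
\end{align*}

\emph{Conclusion.} Extend $u_n-U(x_n)$ by zero to $E$. By \eqref{Eq:bounds}, these functions are bounded in $L^2(0,T;W^{1,2}_o(E))$. Moreover $U(x_n)\to0$. By the compactness argument above, a subsequence of $(u_n,v_n)$ converges weakly to a weak solution $(u^J,v^J)$ of the Cauchy--Dirichlet problem in $E_T$. It has initial datum $v_o$ and satisfies $0\le u^J\le u_o$.

The functional $\mathcal J$ is linear and continuous on $L^2(0,T;W^{1,2}(E))$. Therefore
\[
\mathcal J(u^1)\le1+2\eps<1+3\eps\le\mathcal J(u^{1+4\eps}).
\]
The two solutions are different, and Theorem~\ref{Thm:3} is proved. \qed

\begin{remark}\label{Rmk:periodic}
Take $\be$ odd; in case (c), this means adding the mirrored jumps. Reflect the two solutions oddly across $[x_1=0]$, reflect $A$ accordingly, and extend everything periodically. We obtain two different bounded weak solutions in $\rr^N\times(0,T)$ with the same periodic initial datum.

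Both attain this datum strongly in $L^1_{\loc}$, because they attain it weakly and $v^J\le v_o$ in the slab. If they satisfied \eqref{Eq:Kato}, integration over a period cell would force them to coincide. Hence \eqref{Eq:Kato} fails.

In cases (a) and (b), let $\be_i\to\be$ locally uniformly, where the $\be_i$ are smooth with positive derivative. By Theorem~\ref{Thm:1}, solutions of the regularized equations satisfy \eqref{Eq:Kato}. Under \eqref{Eq:linear} the flux in \eqref{Eq:Kato} is $AD(u_1-u_2)_+$. By the local energy estimate, the inequality therefore passes to locally uniform limits. So the two periodic solutions cannot both be, near every point, locally uniform limits of solutions to these regularized equations.
\end{remark}

\end{document}
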